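# Positivity of the canonical bundle in Arakelov geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a canonically polarized manifold of dimension $n$ over a number field. Give the relative canonical bundle of a normal model its Kähler–Einstein metric. We prove that every algebraic point has height at least $-\frac{3n}{2}\log(3n+3)$. We also prove that the height of every point controls the height of $X$ in moduli, which gives a Northcott property. The same method bounds the Faltings height of Calabi–Yau manifolds from below and produces points of bounded height on Fano manifolds. No semistable reduction is assumed.

## 1. Introduction

Throughout, $F$ is a number field and $X/F$ is smooth, projective and geometrically connected, of dimension $n\ge1$. A *model* $\mathcal X$ is a normal projective flat $\mathcal O_F$-scheme with generic fibre $X$. Its relative canonical divisor is $K_{\mathcal X}$. In Theorems A, B, D and E we assume that $K_{\mathcal X}$ is $\mathbb Q$-Cartier, so that it defines heights.

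A metric $\phi$ on a line bundle is a conjugation-invariant family of continuous metrics, one for each embedding $\sigma:F\to\mathbb C$. Locally $\|s\|^2=|s|^2e^{-\phi}$. We write $\partial\bar\partial\phi$ for the matrix $(\partial^2\phi/\partial z_a\partial\bar z_b)$ and $dV$ for Lebesgue measure. A metric $\kappa$ on $K_X$ is the same as a volume form $e^\kappa dV$. For a smooth metric $\phi$ on $L$,
$$\int\det(\partial\bar\partial\phi)\,dV=\pi^nL^n/n!.\tag{1}$$
For a metrized $\mathbb Q$-line bundle $\overline{\mathcal L}=(\mathcal L,\phi)$ on $\mathcal X$ and $x\in X(\bar F)$, put
$$h_{\overline{\mathcal L}}(x)=\frac{\widehat{\deg}\,x^*\overline{\mathcal L}}{[F(x):\mathbb Q]},\qquad \hat h(\overline{\mathcal L})=\frac{\overline{\mathcal L}^{\,n+1}}{(n+1)[F:\mathbb Q]\,L^n}.$$

### Previous results

Over function fields of characteristic zero, the positivity of the relative canonical bundle is due to Arakelov, Fujita, Kawamata, Viehweg and Kollár. Over number fields the following was known.

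* **Curves.** For semistable curves of genus $g\ge2$ with the Arakelov metric, Faltings [Fa] proved $h_{\bar\omega}(x)\ge\hat h(\bar\omega)/g\ge0$. Lower bounds in terms of the moduli point are due to Bost [Bo1] and X. Yuan [Yu].
* **Abelian varieties.** Bost proved that the Faltings height is at least $-\frac n2\log(2\pi^2)$; see the appendix of [GR].
* **GIT heights.** Bost [Bo1, Bo2], Zhang [Zh2] and Gasbarri [Ga] bounded the heights of semistable cycles and points from below. Maculan [Ma] improved the constants. Chen and Y. Yuan [CY] recently removed the error term for subspaces of tensor products, proving Bost's tensor product conjecture.
* **Kähler–Einstein heights.** These intrinsic heights were developed by Odaka [Od] and Andreasson–Berman [AB1, AB2], with exact values or sharp bounds for special families such as Fermat curves and certain toric varieties.

The GIT bounds concern one projective embedding. They give no bound for the intrinsic heights in the limit, because a logarithmic term diverges [AB1, part I, §6.3]. To my knowledge, no uniform lower bound was known for canonically polarized manifolds of dimension $n\ge 2$.

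### New results

If $K_X$ is ample, let $\phi_{KE}$ be the strictly plurisubharmonic (psh) solution of $\det\partial\bar\partial\phi=e^\phi$, given by the Aubin–Yau theorem [Ya]. Put $\overline K_{\mathcal X}=(K_{\mathcal X},\phi_{KE})$ and
$$C_n=\tfrac{3n}{2}\log(3n+3),\qquad b_n=\tfrac12(n^2+n+4).$$

**Theorem A.** *Suppose $K_X$ is ample. For every model $\mathcal X$ and every $x\in X(\bar F)$,*
$$h_{\overline K_{\mathcal X}}(x)\ge-C_n.$$
*If $K_{\mathcal X}$ is relatively ample, then moreover*
$$h_{\overline K_{\mathcal X}}(x)+C_n\ \ge\ \frac{\hat h(\overline K_{\mathcal X})+C_n}{1+8b_n^{n-1}K_X^n}\ \ge\ 0.$$

This is the analogue of Faltings' inequalities in all dimensions. The constant $C_n$ is independent of the field, the model and the volume $K_X^n$.

Let $M_P$ be the coarse moduli scheme over $\mathbb Q$ of canonically polarized manifolds with Hilbert polynomial $P$. It is quasi-projective [Vi]. Let $h_P$ be the Weil height given by an immersion of $M_P$ in a projective space.

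**Theorem B.** *There are $c,C>0$, depending only on $P$ and the immersion, such that*
$$h_{\overline K_{\mathcal X}}(x)\ge c\,h_P([X])-C$$
*for all $F$, all $X/F$ classified by $M_P$, all models $\mathcal X$ and all $x\in X(\bar F)$. The same bound holds for $\hat h(\overline K_{\mathcal X})$ if $K_{\mathcal X}$ is relatively ample. In particular, bounding $[F:\mathbb Q]$ and either of these heights leaves finitely many $X$ up to $\bar{\mathbb Q}$-isomorphism.*

For an ample $\mathbb Q$-line bundle $A$, let $\varepsilon(A)=\inf (A\cdot Z)/\operatorname{mult}_xZ$ be its Seshadri constant. The infimum is over all curves $Z\subset X_{\bar F}$ and points $x\in Z$. Put
$$\Delta(A)=A^n/\varepsilon(A)^n,\qquad \Gamma(A)=\tfrac12\log\Delta(A)+\tfrac n2\log(8\pi e^2).$$
In the next two theorems $\varepsilon\ge1/b_n$; see §2.

If $qK_X$ is trivial, give the rank one module $H^0(\mathcal X,qK_{\mathcal X})$ the norms $\|\Omega\|_\sigma=(\int_{X_\sigma}|\Omega|^{2/q}dV)^{q/2}$. The *Faltings height* $h_{\rm Fal}(\mathcal X)$ is its arithmetic degree divided by $q[F:\mathbb Q]$.

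**Theorem C.** *If $qK_X$ is trivial, then $h_{\rm Fal}(\mathcal X)\ge-\Gamma(A)$ for every model $\mathcal X$ and every ample line bundle $A$ on $X$.*

**Theorem D.** *Suppose $-K_{\mathcal X}$ is relatively ample. Let $\phi_0$ be a continuous psh metric on $-K_X$ with $\int_{X_\sigma}e^{-\phi_0}dV=1$ for all $\sigma$. Let $h_{\min}$ be the infimum of the corresponding height on $X(\bar F)$. Then*
$$0\le\hat h(-K_{\mathcal X},\phi_0)-h_{\min}\le16(n+1)\,\Delta(-K_X)\,\bigl(\Gamma(-K_X)-h_{\min}\bigr).$$
*In particular $h_{\min}\le\Gamma(-K_X)$.*

By the boundedness of Fano manifolds [KMM], $\Gamma(-K_X)$ is bounded in terms of $n$. Berman [Be] derived a bound of this form for $h_{\min}$, for K-semistable $X$, from the height conjecture of [AB1]. Theorem D gives it unconditionally and without K-stability, with a different constant.

These results rest on a general adjunction inequality, Proposition 4.1. Its simplest form is the following.

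**Theorem E.** *Let $\mathcal L$ be a relatively ample $\mathbb Q$-line bundle on $\mathcal X$ with $\varepsilon(L)>2n+2$. Let $\phi$ be a smooth psh metric with $h_{(\mathcal L,\phi)}\ge0$ on $X(\bar F)$. Then $L+K_X$ is ample. If $\chi_0$ is the strictly psh metric on it with $\det\partial\bar\partial\chi_0=e^{\chi_0-\phi}$, then*
$$h_{(\mathcal L+K_{\mathcal X},\,\chi_0)}\ge-\tfrac n2\log(4e)\quad\text{on }X(\bar F).$$

I do not claim that the constants are optimal, and I do not prove the conjecture of [AB1]. The proofs need the generic fibre to be smooth.

### Method

Wronskians of integral sections of $kL$ are integral sections of adjoint bundles. Their use for positivity goes back to Arakelov's argument with Weierstrass points. The difficulty is to bound their archimedean norms uniformly in $X$.

We do this by applying the Kempf–Ness inequality [KN] to the higher fundamental forms of the embedding, in place of its Chow point. These forms are the multiplication tensors of a polynomial ring, so they are always semistable. As a result, a suitable average of Wronskian metrics is a subsolution of a Monge–Ampère equation. The factorials in the divided derivatives cancel the divergent term $n\log k$.

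## 2. Preliminaries

### Seshadri constants

For $L$ ample put $T(L)=L^n/\varepsilon(L)^{n-1}$. Both $\varepsilon$ and $T$ are homogeneous of degree one. On the blow-up of a point $x$, the class $L-\varepsilon(L)E$ is nef. Intersect its $(n-1)$-st power with the class itself, and with the strict transform of a divisor. This gives
$$T(L)\ge\varepsilon(L),\qquad \operatorname{ord}_xs\le kT(L)\quad\text{for }0\ne s\in H^0(X,kL).\tag{2}$$

We need two more facts.

**(S1)** *If $\varepsilon(L)>2n+2$, then for all sufficiently divisible $k$, the bundle $kL$ generates $(2n+2)k$-jets at every point.*

At a given point this holds for some $k$ by Demailly's theorem [La, 5.1.17]. The condition is open, and products of sections show that it passes to multiples of $k$. Quasi-compactness gives a common $k$.

**(S2)** *If $A$ is an ample line bundle and $K_X$ is numerically $A$, $0$ or $-A$, then $\varepsilon(A)\ge1/b_n$.*

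Indeed, $K_X+(b_n-1)A$ is globally generated [AS]. An ample globally generated line bundle has $\varepsilon\ge1$ [La, 5.1.18].

### Smooth models

A *smooth model* is a smooth, separated, surjective $\mathcal O_F$-scheme $\mathcal U$ of finite type with generic fibre $X$. It need not be proper.

**Lemma 2.1.** *Let $\mathcal X$ be a model. Every finite extension of $F$ lies in a finite extension $F'$ with the following properties. Let $\mathcal X'$ be the normalization of $\mathcal X\otimes\mathcal O_{F'}$, let $p:\mathcal X'\to\mathcal X$ be the projection, and let $\mathcal U$ be the smooth locus of $\mathcal X'/\mathcal O_{F'}$.*

1. *$\mathcal U$ is a smooth model of $X_{F'}$, and $\mathcal X'\setminus\mathcal U$ has codimension at least two.*
2. *$\mathcal K:=p^*K_{\mathcal X}|_{\mathcal U}$ is the sum of $K_{\mathcal U}$ and an effective vertical divisor.*
3. *$H^0(\mathcal U,qK_{\mathcal U})\subset H^0(\mathcal X,qK_{\mathcal X})\otimes\mathcal O_{F'}$ for all $q\ge1$.*

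*Proof.* The reduced fibre theorem ([BLR], [St, Tag 09IL]) gives $F'$ such that $\mathcal U$ is dense in every fibre. This proves the first assertion.

For the others we may restrict to the regular locus of $\mathcal X$, which is a local complete intersection over $\mathcal O_F$. There the dualizing sheaf $\omega$ is invertible and commutes with base change. Duality for the finite normalization map gives $\omega_{\mathcal X'}=\mathfrak c\cdot p^*\omega$, where $\mathfrak c$ is the conductor. Both assertions follow, since $\mathfrak c$ is an ideal of $\mathcal O_{\mathcal X'}$ contained in $\mathcal O_{\mathcal X}\otimes\mathcal O_{F'}$. ∎

Normalized heights do not change under pullback by $p$. After applying the lemma we rename $F'$ as $F$.

### Small sections

Let $(\mathcal L,\phi)$ be a metrized $\mathbb Q$-line bundle on a smooth model $\mathcal U$, with $L$ ample. Write $\|s\|_\sigma$ for the supremum norm on $X_\sigma(\mathbb C)$, and $\operatorname{av}_\sigma$ for the average over embeddings. For a nonempty finite set $S$ of nonzero elements of $H^0(\mathcal U,k\mathcal L)$, put
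$$\mu(S)=-\frac1k\operatorname{av}_\sigma\log\max_{s\in S}\|s\|_\sigma .$$
This number is unchanged if all elements of $S$ are raised to the same power. Define:

* $\mu^+(\mathcal L,\phi)$, the supremum of $\mu(S)$ over all $k$ and $S$ (singletons suffice);
* $\mu^-(\mathcal L,\phi)$, the supremum over those $S$ with no common zero on $X$.

Both are homogeneous in $(\mathcal L,\phi)$. They do not decrease if $\phi$ increases or if an effective vertical divisor is added to $\mathcal L$. Adding constants $c_\sigma$ to $\phi$ adds $\frac12\operatorname{av}_\sigma c_\sigma$ to both.

**Lemma 2.2.** $-\infty<\mu^-\le\mu^+<\infty$.

*Proof.* The first inequality follows by clearing denominators. For the last we may extend $F$. By Rumely's theorem on integral points [MB], we may then assume that there is $x\in\mathcal U(\mathcal O_F)$. We may also assume that $\mathcal L$ is a line bundle and that $x^*\mathcal L$ and $x^*\Omega^1_{\mathcal U}$ are free.

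A nonzero $s\in H^0(\mathcal U,k\mathcal L)$ has order $j\le kT(L)$ at $x_F$. Its leading term is a nonzero element of $x^*(\operatorname{Sym}^j\Omega^1_{\mathcal U}\otimes k\mathcal L)$. A nonzero coordinate of this term is an algebraic integer. By Cauchy's estimates its absolute value at $\sigma$ is at most $C^k\|s\|_\sigma$, with $C$ independent of $k$ and $s$. Hence $\mu(\{s\})\le\log C$. ∎

Suppose now that $\mathcal U$ comes from Lemma 2.1 and that $\overline{\mathcal L}$ is pulled back from $\mathcal X$. Sections on $\mathcal U$ extend to $\mathcal X'$ by normality. Evaluating them at points gives
$$h_{\overline{\mathcal L}}(x)\ge\mu^-\quad\text{for all }x\in X(\bar F).\tag{3}$$
If $\mathcal L$ is relatively ample and $\phi$ is psh, then
$$\mu^-=\inf_xh_{\overline{\mathcal L}}(x)\le\hat h(\overline{\mathcal L})\le\mu^+.\tag{4}$$
These three relations are, respectively, Zhang's arithmetic ampleness theorem, his inequality for successive minima, and the arithmetic Hilbert–Samuel theorem combined with Minkowski's theorem [Zh1]. The case of continuous psh metrics follows from the smooth case by uniform approximation.

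## 3. A differential inequality for Wronskians

Let $V_j$ be the space of homogeneous polynomials of degree $j$ in $\xi_1,\dots,\xi_n$. Put
$$g_j=\dim V_j,\qquad r_j=g_0+\dots+g_j=\binom{n+j}{n},$$
so that $(n+j)g_j=nr_j$.

The *Fock product* is the hermitian product for which the $\xi^\alpha/\sqrt{\alpha!}$ are orthonormal. It is $U(n)$-invariant, and the adjoint of multiplication by $\xi_a$ is $\partial/\partial\xi_a$. For any hermitian product $h$ on $V_j$, put $v(h)=g_j^{-1}\log\det h$, the determinant being taken in a Fock-orthonormal basis.

**Lemma 3.1.** *Let $h,h'$ be hermitian products on $V_j,V_{j+1}$. Let $\Theta$ be the Gram matrix of the $n$ multiplication maps $\xi_a:V_j\to V_{j+1}$, for the Hilbert–Schmidt product defined by $h,h'$. Then*
$$(\det\Theta)^{1/n}\ge r_j\,e^{v(h')-v(h)}.$$

*Proof.* After a unitary change of variables, $\Theta$ is diagonal, with entries $\theta_a>0$. Choose Fock-orthonormal bases $(p_\lambda)$ of $V_j$ and $(q_\nu)$ of $V_{j+1}$ that are orthogonal for $h$ and $h'$. Let $y_\lambda$ and $y'_\nu$ be their squared lengths for $h$ and $h'$. Put
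$$c_{a\lambda\nu}=|\langle\xi_ap_\lambda,q_\nu\rangle_{\rm Fock}|^2/(nr_j).$$

We have $\sum_a\partial_{\xi_a}\xi_a=n+j$ on $V_j$, and $\sum_a\xi_a\partial_{\xi_a}=j+1$ on $V_{j+1}$. The trace of $\partial_{\xi_a}\xi_a$ on $V_j$ is independent of $a$. So $c$ is a probability distribution whose three marginals are uniform.

Since $\theta_a=nr_j\sum_{\lambda,\nu}c_{a\lambda\nu}\,y'_\nu/y_\lambda$, the inequality of arithmetic and geometric means gives
$$1=r_j\sum_{a,\lambda,\nu}c_{a\lambda\nu}\frac{y'_\nu}{y_\lambda\theta_a}\ \ge\ r_j\,e^{v(h')-v(h)}(\det\Theta)^{-1/n}.\qquad∎$$

**Proposition 3.2.** *Let $k\ge1$ be an integer and $M=(2n+2)k$. Let $\mathbf s$ be a holomorphic map from an open subset of $\mathbb C^n$ to $\mathbb C^N$. Suppose that the vectors $\partial^\alpha\mathbf s$, $|\alpha|\le M$, are linearly independent at every point. Put*
$$\psi_m=\frac1{r_m}\log\Bigl|\bigwedge_{|\alpha|\le m}\frac{\partial^\alpha\mathbf s}{\alpha!}\Bigr|^2,\qquad \Psi=\frac1{k(M+1)}\sum_{m=0}^M\psi_m .$$
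*Then $\Psi$ is smooth and strictly psh, and*
$$\Psi-\tfrac1k\log|\mathbf s|^2\le\log\det\partial\bar\partial\Psi+n\log(4e).$$

*Proof.* Each $\psi_m$ is smooth and psh. At a given point let $O_j\subset\mathbb C^N$ be the span of the $\partial^\alpha\mathbf s$ with $|\alpha|\le j$, and let $O_{-1}=0$. Identify $V_j$ with $O_j/O_{j-1}$ by $\xi^\alpha\mapsto\partial^\alpha\mathbf s$. Let $h_j$ be the quotient product, and put $v_j=v(h_j)$. Gram–Schmidt orthogonalization gives
$$\psi_m=\frac1{r_m}\sum_{|\alpha|\le m}\bigl(v_{|\alpha|}-\log\alpha!\bigr),\qquad v_0=\log|\mathbf s|^2.\tag{5}$$

The matrix $r_j\partial\bar\partial\psi_j$ is the pullback of the Plücker metric under the map $z\mapsto O_j$ to the Grassmannian. It is therefore the Hilbert–Schmidt Gram matrix of the $n$ maps $O_j\to\mathbb C^N/O_j$ induced by $\partial/\partial z_a$. For $j<M$, these maps vanish on $O_{j-1}$ and take values in $O_{j+1}/O_j$. Under our identifications they are the multiplications by $\xi_a$. Lemma 3.1 gives
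$$v_{j+1}-v_j\le\tfrac1n\log\det\partial\bar\partial\psi_j\qquad(0\le j<M).\tag{6}$$
In particular $\Psi$ is strictly psh. (For $n=1$, (6) is an equality, the classical infinitesimal Plücker formula.)

Choose $m$ uniformly at random in $\{0,\dots,M\}$, and then $\alpha$ uniformly among the multi-indices with $|\alpha|\le m$. For given $m$, the numbers $\alpha_1,\dots,\alpha_n,m-|\alpha|$ play symmetric roles. Hence $\mathbb E\,\alpha_a=\mathbb E\,m/(n+1)=k$. By (5),
$$k\Psi=\mathbb E\,v_{|\alpha|}-\mathbb E\log\alpha!.$$
The inequality $\log t!\ge t\log t-t$ and Jensen's inequality give
$$\mathbb E\log\alpha!\ge nk(\log k-1).\tag{7}$$

For $0\le j<M$ put $t_j=\mathbb P(|\alpha|>j)/(nk)$. These numbers sum to $\mathbb E|\alpha|/(nk)=1$. They satisfy $t_j\le M/(nk(M+1))$, because $\alpha=0$ when $m=0$. Thus
$$\sum_jt_j\,\partial\bar\partial\psi_j\le\frac Mn\,\partial\bar\partial\Psi\le4k\,\partial\bar\partial\Psi.$$
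By (6) and the concavity of $\log\det$,
$$\mathbb E\,v_{|\alpha|}\le v_0+k\sum_jt_j\log\det\partial\bar\partial\psi_j\le v_0+k\log\det\partial\bar\partial\Psi+nk\log(4k).$$
Subtract (7) and divide by $k$. The terms in $\log k$ cancel. ∎

## 4. The adjunction inequality

**Proposition 4.1.** *Let $(\mathcal L,\phi)$ be a metrized $\mathbb Q$-line bundle on a smooth model $\mathcal U$, with $L$ ample and $\varepsilon(L)>2n+2$. Write $\mu^\pm=\mu^\pm(\mathcal L,\phi)$. For every $\eta>0$ there is a smooth strictly psh metric $\chi$ on $L+K_X$ such that*
$$e^{\chi-\phi}\le\det\partial\bar\partial\chi\tag{8}$$
*and*
$$\mu^-(\mathcal L+K_{\mathcal U},\chi)\ge\mu^-+\frac{\mu^+-\mu^-}{8T(L)}-\frac n2\log(4e)-\eta.\tag{9}$$

*Proof.* Write $T=T(L)$.

**Step 1: Wronskians are integral.** Let $\mathcal A$ be a line bundle on $\mathcal U$. Since $\mathcal U$ is smooth, the sheaf of relative principal parts $P^m(\mathcal A)$ is locally free. It has a filtration with quotients $\operatorname{Sym}^j\Omega^1_{\mathcal U}\otimes\mathcal A$ for $0\le j\le m$. As $\det\operatorname{Sym}^j\Omega^1_{\mathcal U}=(jg_j/n)K_{\mathcal U}$, we get
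$$\det P^m(\mathcal A)=r_m\Bigl(\mathcal A+\frac m{n+1}K_{\mathcal U}\Bigr).$$
For a family $I$ of $r_m$ sections of $\mathcal A$, the exterior product of their $m$-jets is a section $W_I$ of this line bundle on all of $\mathcal U$. In local holomorphic coordinates,
$$W_I=\pm\det\bigl(\partial^\alpha s/\alpha!\bigr)_{|\alpha|\le m,\ s\in I}.$$

**Step 2: choice of sections.** Choose $S\subset H^0(\mathcal U,k_0\mathcal L)$ without common zero on $X$, with $\mu(S)$ close to $\mu^-$. Choose $s_*\in H^0(\mathcal U,k_0\mathcal L)$ with $\mu(\{s_*\})\ge\mu(S)$ and $\mu(\{s_*\})$ close to $\mu^+$. By taking powers we may use the same even $k_0$ for both, and assume that (S1) holds for all multiples of $k_0$. Put
$$u_\sigma=\frac1{k_0}\log\max_{s\in S}\|s\|_\sigma,\qquad u_\sigma^*=\frac1{k_0}\log\|s_*\|_\sigma .$$

Since $L$ is ample and $S$ has no common zero, $\bigoplus_jH^0(X,jk_0L)$ is a finite module over $F[S]$. Take homogeneous generators that are integral on $\mathcal U$, and multiply them by monomials in $S$. For every multiple $k$ of $k_0$ we obtain a basis $S_k$ of $H^0(X,kL)$ consisting of integral sections with
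$$\|s\|_\sigma\le Ce^{ku_\sigma},$$
where $C$ is independent of $k$.

Let $k$ be a large multiple of $k_0$, and put $M=(2n+2)k$. Let $l$ be the largest multiple of $k_0$ with $lT\le k/2$. Put
$$S'=s_*^{l/k_0}S_{k-l}\subset H^0(\mathcal U,k\mathcal L).$$

**Step 3: the metric.** At the embedding $\sigma$, multiply the elements of $S_k$ by $e^{-ku_\sigma}$ and those of $S'$ by $e^{-(k-l)u_\sigma-lu^*_\sigma}$. Let $\mathbf s$ be the vector formed by all these $N=O(k^n)$ sections. Then
$$\log|\mathbf s|^2\le k\phi+\log(NC^2).$$
By (S1), Proposition 3.2 applies to $\mathbf s$ in local coordinates.

The function $e^{r_m\psi_m}$ is the sum of the $|W_I|^2$ over all $r_m$-element subfamilies of $\mathbf s$. By Step 1, $\psi_m$ is a global metric on $kL+\frac m{n+1}K_X$. So $\Psi$ is a metric on $L+K_X$. By Proposition 3.2, inequality (8) holds for
$$\chi=\Psi-n\log(4e)-\tfrac1k\log(NC^2).$$

**Step 4: nonvanishing Wronskians.** Put $d_m=r_{m-k/2}$ if $m\ge k/2$, and $d_m=0$ otherwise. Call a family $I_m$ *admissible* if it consists of $d_m$ elements of $S'$ and $r_m-d_m$ elements of $S_k$. We claim that for every $x\in X(\bar F)$ and $m\le M$, some admissible $I_m$ has $W_{I_m}(x)\neq0$.

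By (2) we have $(2n+2)l\le k/2$. So $S_{k-l}$ generates jets of order $M-k/2$. If $m\ge k/2$, choose $d_m$ elements of $S_{k-l}$ with independent $(m-k/2)$-jets at $x$. Again by (2), $s_*^{l/k_0}$ has order at most $k/2$ at $x$. The corresponding $d_m$ elements of $S'$ therefore have independent $m$-jets. Since $S_k$ generates $m$-jets, in all cases we can complete to a basis using elements of $S_k$. This proves the claim.

For $m\ge nk$ we have
$$\frac{d_m}{r_m}=\prod_{i=1}^n\Bigl(1-\frac{k/2}{m+i}\Bigr)\ge\frac12 .$$
This covers at least half of the values of $m$. Hence
$$\rho:=\frac1{M+1}\sum_{m=0}^M\frac{d_m}{r_m}\ge\frac14.$$

**Step 5: the estimate.** Let $R$ be a common multiple of $r_0,\dots,r_M$, and put $q=R(M+1)k$. Let $\Sigma$ be the set of nonzero products
$$w=\prod_{m=0}^MW_{I_m}^{R/r_m}$$
with all $I_m$ admissible. By Step 1, $\Sigma\subset H^0(\mathcal U,q(\mathcal L+K_{\mathcal U}))$. By Step 4, $\Sigma$ has no common zero on $X$.

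Undoing the scaling of Step 3 gives
$$\log|W_{I_m}|\le\tfrac12r_m\psi_m+r_mku_\sigma+d_ml(u_\sigma^*-u_\sigma).$$
For the metric $\chi$ we therefore have
$$\frac1q\log\|w\|_\sigma\le u_\sigma+\frac{\rho l}k(u^*_\sigma-u_\sigma)+\frac n2\log(4e)+\frac{\log(NC^2)}{2k}.$$
Average over $\sigma$ and use $\rho\ge\frac14$:
$$\mu(\Sigma)\ge\mu(S)+\frac l{4k}\bigl(\mu(\{s_*\})-\mu(S)\bigr)-\frac n2\log(4e)-\frac{\log(NC^2)}{2k}.$$
As $k\to\infty$, the ratio $l/k$ tends to $1/(2T)$ and the last term tends to $0$. This proves (9). ∎

## 5. Proofs of Theorems A, C, D and E

In each proof we first apply Lemma 2.1, and use its $\mathcal U$ and $\mathcal K$. We also use the maximum principle: at a maximum of $\chi-\chi'$, with $\chi$ psh and both smooth, $\det\partial\bar\partial\chi\le\det\partial\bar\partial\chi'$.

### Proof of Theorem E

By (4), $\mu^-(\mathcal L,\phi)\ge0$. Take $\chi$ from Proposition 4.1. It is strictly psh, so $L+K_X$ is ample, and $\chi_0$ exists by [Ya]. At a maximum of $\chi-\chi_0$, inequality (8) gives $e^{\chi-\phi}\le e^{\chi_0-\phi}$. So $\chi\le\chi_0$ everywhere. Now (9) and Lemma 2.1 give
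$$\mu^-(\mathcal L+\mathcal K,\chi_0)\ge-\tfrac n2\log(4e)-\eta.$$
Let $\eta\to0$ and apply (3). ∎

### Proof of Theorem A

Write $\phi=\phi_{KE}$, $\mu^\pm=\mu^\pm(\mathcal K,\phi)$ and $T=T(K_X)$. Let $a>(2n+2)/\varepsilon(K_X)$ be rational, and apply Proposition 4.1 to $(a\mathcal K,a\phi)$. At a maximum of $\chi-(a+1)\phi$,
$$e^{\chi-a\phi}\le\det\partial\bar\partial\chi\le(a+1)^ne^\phi.$$
Thus $\chi\le(a+1)\phi+n\log(a+1)$ everywhere. Since $a\mathcal K+K_{\mathcal U}\le(a+1)\mathcal K$, inequality (9) gives
$$(a+1)\mu^-+\frac n2\log(a+1)\ge a\mu^-+\frac{\mu^+-\mu^-}{8T}-\frac n2\log(4e)-\eta .$$
By Lemma 2.2 we may cancel $a\mu^-$. Passing to the limit in $a$ and $\eta$, we obtain
$$\mu^-+\frac n2\log\Bigl(4e\Bigl(1+\frac{2n+2}{\varepsilon(K_X)}\Bigr)\Bigr)\ge\frac{\mu^+-\mu^-}{8T}\ge0 .$$

By (S2), $T\le b_n^{n-1}K_X^n$. Also
$$4e\bigl(1+(2n+2)b_n\bigr)\le8e(n+1)^3\le(3n+3)^3.$$
It follows that $\mu^-\ge-C_n$ and
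$$\mu^-+C_n\ge\frac{\mu^++C_n}{1+8b_n^{n-1}K_X^n}.\tag{10}$$
The theorem follows from (3) and (4). ∎

### Proof of Theorem C

Let $\Omega$ generate $H^0(X,qK_X)$. In each closed fibre of $\mathcal U$, keep only the components along which $\Omega$ has minimal order. This gives a smooth model $\mathcal U_0$ on which $qK_{\mathcal U_0}$ is the pullback of the module $\Lambda=H^0(\mathcal U,qK_{\mathcal U})$. By Lemma 2.1,
$$h:=\frac{\widehat{\deg}\,\Lambda}{q[F:\mathbb Q]}\le h_{\rm Fal}(\mathcal X).$$

Let $\kappa$ be the flat metric on $K_X$ with $\int e^\kappa dV=1$. The pointwise $\kappa$-norm of $\Omega$ is constant and equals the norm used to define $h_{\rm Fal}$. A tensor power of $\Lambda$ is free. Hence, for any $(\mathcal L,\phi)$ on $\mathcal U_0$ with $L$ ample,
$$\mu^-(\mathcal L+K_{\mathcal U_0},\phi+\kappa)=\mu^-(\mathcal L,\phi)+h.$$

Let $\mathcal L$ extend $aA$, where $a>(2n+2)/\varepsilon(A)$ is rational. Put $V=\pi^na^nA^n/n!$. By (1) and Yau's theorem [Ya], there is a smooth psh metric $\phi$ on $aA$ with $\det\partial\bar\partial\phi=Ve^\kappa$. Take $\chi$ from Proposition 4.1. The maximum principle, applied to $\chi-\phi-\kappa$, gives $\chi\le\phi+\kappa+\log V$.

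Insert this in (9) and cancel $\mu^-(\mathcal L,\phi)$, which is finite by Lemma 2.2. We get
$$h\ge-\tfrac12\log\bigl((4e)^nV\bigr).$$
Let $a\to(2n+2)/\varepsilon(A)$ and use $(n+1)^n/n!\le e^n$. The result is $h\ge-\Gamma(A)$. ∎

### Proof of Theorem D

Let $\nu_\sigma$ be the probability measure $e^{-\phi_0}dV$ on $X_\sigma(\mathbb C)$. For a continuous psh metric $\phi$ on $-K_X$, write $\mu^\pm(\phi)=\mu^\pm(-\mathcal K,\phi)$ and
$$D(\phi)=\mu^-(\phi)-\tfrac12\operatorname{av}_\sigma\int(\phi-\phi_0)\,d\nu_\sigma .$$
By the $L^1$-compactness of sup-normalized psh metrics, $\sup(\phi-\phi_0)-\int(\phi-\phi_0)\,d\nu_\sigma$ is bounded independently of $\phi$. Therefore $D^*=\sup_\phi D(\phi)$ is finite.

Let $a>(2n+2)/\varepsilon(-K_X)$ be rational, and put $T=T(-K_X)$. Apply Proposition 4.1 to $(-a\mathcal K,a\phi)$. The metric $\chi$ on $-(a-1)K_X$ is strictly psh, so $a>1$. Write $\chi=(a-1)\phi'$. Integrating (8) and using (1) gives
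$$\int e^{(a-1)(\phi'-\phi_0)-a(\phi-\phi_0)}\,d\nu_\sigma\le V:=\pi^na^n(-K_X)^n/n!.$$

Put $G=\frac12\log((4e)^nV)$. Apply Jensen's inequality to this integral, and combine the result with (9) and $-a\mathcal K+K_{\mathcal U}\le-(a-1)\mathcal K$. This gives
$$aD(\phi)+\frac{\mu^+(\phi)-\mu^-(\phi)}{8T}\le(a-1)D(\phi')+G+\eta\le(a-1)D^*+G+\eta.$$
Let $\eta\to0$. Taking the supremum over $\phi$ yields $D^*\le G$. Taking $\phi=\phi_0$ then yields
$$\mu^+(\phi_0)-\mu^-(\phi_0)\le8aT\,\bigl(G-\mu^-(\phi_0)\bigr).$$
Let $a\to(2n+2)/\varepsilon(-K_X)$. Then $8aT\to16(n+1)\Delta(-K_X)$, and the limit of $G$ is at most $\Gamma(-K_X)$. Conclude by (4). ∎

## 6. Proof of Theorem B

By (3), (4) and (10), it suffices to prove
$$\mu^+(K_{\mathcal U},\phi_{KE})\ge c\,h_P([X])-C\tag{11}$$
for every smooth model $\mathcal U$ of $X$ over a sufficiently large number field. So we need only one small pluricanonical form. We obtain it by restriction from a family.

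By Noetherian induction, it is enough to treat $[X]$ in some dense open subset of a given irreducible closed subset $Z\subset (M_P)_{\bar{\mathbb Q}}$. If $Z$ is a point, Theorem A already gives the bound of Theorem B. Assume $\dim Z>0$.

**Step 1: the family.** Some variety, generically finite and dominant over $Z$, carries a family inducing its map to $M_P$. Apply weak semistable reduction [AK, Theorem 0.3 and §6] to this family. We get a morphism $f:Y\to B$ of projective varieties with the following properties.

* $B$ is smooth, and $Y$ is Gorenstein with canonical singularities.
* $f$ is flat and toroidal, with reduced fibres.
* There is a dominant generically finite map $B\dashrightarrow Z$, $b\mapsto[X_b]$, and $Y_b$ is birational to $X_b$ for general $b$.

The fibres are of general type and have maximal variation. By the theorem of Viehweg and Kollár [Ko], some $f_*\mathcal O(m_0K_{Y/B})$ is big. Fix a very ample $A$ on $B$. Bigness means that a reflexive symmetric power of this sheaf, twisted by $-A$, is generically generated by global sections. Since $f$ is flat and $Y$ is normal, multiplication of forms gives a nonzero section
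$$\beta\in H^0(Y,mK_{Y/B}-f^*A)$$
for some $m\ge1$. As $K_{Y/B}$ is also $f$-big, it is big.

Let $a_0,\dots,a_r$ be a basis of $H^0(B,A)$, and put $\beta_i=\beta f^*a_i\in H^0(Y,mK_{Y/B})$.

**Step 2: logarithmic forms.** Let $D_Y,D_B$ be the toroidal boundaries. The sheaf $\Omega^1_{Y/B}(\log)$ is locally free of rank $n$, with determinant $K_{Y/B}+D_Y-f^*D_B$. Because the fibres are reduced, $D_Y-f^*D_B$ is effective.

Let $\tilde Y\to Y$ be a toroidal resolution with simple normal crossing boundary. The sheaf $\Omega^1_{Y/B}(\log)$ pulls back to $\Omega^1_{\tilde Y/B}(\log)$. The latter has Zariski-local bases consisting of logarithmic differentials of rational functions. So there are nonzero rational functions $x_1,\dots,x_J$ and a finite open cover of $\tilde Y$ with the following property. Each member of the cover has a relative form
$$\omega=d\log x_{j_1}\wedge\dots\wedge d\log x_{j_n}$$
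such that every $u\in H^0(Y,dK_{Y/B})$, $d\ge1$, equals $g_u\omega^d$ with $g_u$ regular on that member.

Since $K_{Y/B}$ is big, we can write $x_j=P_j/Q_j$ with $P_j,Q_j\in H^0(Y,lK_{Y/B})$ for a common $l$. Put
$$q=m+3Jl,\qquad\gamma_i=\beta_i\prod_{j=1}^JP_j^2Q_j\in H^0(Y,qK_{Y/B}).$$
All these data are defined over a number field $F_0$. We need the following uniform bound.

> $(*)$ There are constants $c_v\ge1$, equal to $1$ for almost all places $v$ of $F_0$, with this property. Every point of $\tilde Y$ with values in a valued extension of $(F_0,v)$ lies in a member of the cover for which, at that point, $|g_u|\le c_v$ for all $u\in\{\beta_i,P_j,Q_j\}$.

To see this, refine the cover to one of the form $\{t_\lambda\ne0\}$, where the $t_\lambda$ are sections of one ample line bundle. They define a finite map to a projective space. So on $\{t_\lambda\neq0\}$ each $g_u$ is integral over the ring generated over $F_0$ by the ratios $t_{\lambda'}/t_\lambda$. Given a point, choose $\lambda$ with $|t_\lambda|$ maximal there. The integral equations then give $(*)$.

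From now on, $b\in B(\bar{\mathbb Q})$ lies in a dense open set where $\tilde Y_b$ is smooth and birational to $X_b$, and where $\beta,P_j,Q_j$ do not vanish identically on the fibre. The forms $\beta_i,P_j,Q_j$ restrict to regular pluricanonical forms on $X=X_b$. We work over a sufficiently large $F\supset F_0(b)$. All constants below are independent of $b$, $F$ and $\mathcal U$.

**Step 3: finite places.** A component of a closed fibre of $\mathcal U$ defines an absolute value on $F(X)$. Since $\mathcal U$ is smooth, each $x_j$ is a constant times a unit at the generic point of this component. So every $d\log x_j$, and hence every $\omega$, is regular there.

Apply $(*)$ to the generic point of $\tilde Y_b$, viewed as a point with values in the valued field $F(X)$. It follows that there is a fixed integer $N_0\ge1$ with
$$N_0\gamma_i|_X\in H^0(\mathcal U,qK_{\mathcal U})\quad\text{for all }i.\tag{12}$$

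**Step 4: infinite places.** Fix $\sigma$, and fix $i$ with $\beta_i|_X\ne0$. Put $\delta=1/q$. In the manner of Carlson and Griffiths, define a singular metric $\chi$ on $K_X$ by
$$e^\chi=|\beta_i|^{2\delta}\prod_j|P_jQ_j|^{2\delta}\bigl(|P_j|^{2\delta}+|Q_j|^{2\delta}\bigr).$$
Then $e^\chi\ge|\gamma_i|^{2\delta}$. Where $e^\chi>0$, the metric is smooth, and
$$\partial\bar\partial\chi=\delta^2\sum_jw_j\,\partial\log x_j\otimes\overline{\partial\log x_j},\qquad w_j=\frac{|P_jQ_j|^{2\delta}}{(|P_j|^{2\delta}+|Q_j|^{2\delta})^2}\le1.$$
Hence $\det\partial\bar\partial\chi\ge\delta^{2n}|\omega|^2\prod_jw_j$ for each of our forms $\omega$.

At a general point choose $\omega$ by $(*)$. Since $\delta(m+3Jl)=1$,
$$\frac{e^\chi}{\prod_jw_j}=|\beta_i|^{2\delta}\prod_j\bigl(|P_j|^{2\delta}+|Q_j|^{2\delta}\bigr)^3\le C|\omega|^2.$$
Thus $e^\chi\le C'\det\partial\bar\partial\chi$ on a dense open set. By continuity this holds wherever $e^\chi>0$.

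The continuous function $e^{\chi-\phi_{KE}}$ attains a positive maximum on $X_\sigma(\mathbb C)$. At that point $e^\chi\le C'\det\partial\bar\partial\phi_{KE}=C'e^{\phi_{KE}}$. So $e^\chi\le C'e^{\phi_{KE}}$ everywhere. For the Kähler–Einstein norm this gives
$$\|\gamma_i|_X\|_\sigma\le C''.\tag{13}$$

**Step 5: conclusion.** As $F$ is sufficiently large, we can choose homogeneous coordinates $a_i(b)\in\mathcal O_F$ that generate the unit ideal. Then $\gamma_i|_X=a_i(b)\gamma$ for a single nonzero $\gamma\in H^0(X,qK_X)$.

By (12), $N_0\gamma$ is integral on $\mathcal U$. By (13), $\|\gamma\|_\sigma\le C''/\max_i|\sigma(a_i(b))|$. Writing $h_A$ for the Weil height in the coordinates $a_i$, we obtain
$$\mu^+(K_{\mathcal U},\phi_{KE})\ge\mu(\{N_0\gamma\})\ge\frac{h_A(b)-\log(N_0C'')}{q}.$$
Finally, $B\dashrightarrow M_P$ is a rational map, so $h_P([X_b])\le C_1h_A(b)+C_2$ on a dense open subset of $B$. The image of that subset contains a dense open subset of $Z$. This proves (11), and with it the inequalities of Theorem B. The finiteness statement follows from Northcott's theorem. ∎
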